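\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\PZ}{\mathsf{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Fast Fourier Transforms on Solvable Groups}
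\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier transform on a finite group $G$ is the decomposition of its group algebra into matrix algebras. We prove that for every solvable group it can be computed with $O(|G|\log|G|)$ arithmetic operations, and by a quantum circuit whose size is polynomial in the number of bits of a group element. The method has a parallel in the mirabolic Hecke algebra: we replace translations by idempotents that average over lines, and we adjoin a vector when the translations do not commute. For arbitrary finite groups, we reduce the problem of computing the transform with $|G|^{1+o(1)}$ operations to a question about simple groups of Lie type of bounded rank.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Let $G$ be a finite group. Functions on $G$ form an algebra $\CC[G]$ under convolution. If we pick one unitary matrix representation $\pi$, of degree $d_\pi$, in each irreducible class, we get an isomorphism
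\begin{equation}\label{ft}
\CC[G]\longrightarrow\bigoplus_\pi M_{d_\pi}(\CC),\qquad f\longmapsto\Big(\sum_{g\in G}f(g)\pi(g)\Big)_\pi ,
\end{equation}
called a \emph{Fourier transform} on $G$. There are two standard ways to measure its cost, and in both we are free to choose the bases of the representations.

The first is the least number $L(G)$ of additions, subtractions and multiplications by constants that evaluate \eqref{ft}. It has long been conjectured that $L(G)=O(|G|\log^c|G|)$ for an absolute constant $c$, see \cite{MR1}. The second is the size of a quantum circuit for the unitary map
\begin{equation}\label{qft}
\ket{g}\longmapsto\sum_{\pi}\sum_{i,j}\sqrt{\frac{d_\pi}{|G|}}\;\pi(g)_{ij}\,\ket{\pi,i,j}.
\end{equation}
Here the problem is to find the groups for which polynomial size suffices, see \cite{MRR,CvD}.

\subsection{} Both questions have been open for solvable groups. Beth and Clausen (\cite{Bet,Cla}) proved that $L(G)=O(|G|^{3/2})$ in this case. Baum (\cite{Ba}) obtained $O(|G|\log|G|)$ for supersolvable groups, by a method that relies on their representations being monomial. Rockmore (\cite{Roc}) applied Clifford theory to extensions with abelian quotient. To our knowledge, the best bound for general solvable groups is $O(|G|^{\omega/2+\ee})$, where $\omega$ is the exponent of matrix multiplication. It is due to Hsu and Umans (\cite{HU}), and Umans (\cite{Um}) extended it to all finite groups. It comes close to linear only if $\omega=2$.

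Polynomial quantum circuits are known for abelian groups (\cite{Ki}), for symmetric groups (\cite{Bea}), and for several families of extensions, including metabelian groups and wreath products (\cite{Ho,PRB,MRR}). The general theorem of Moore, Rockmore and Russell in \cite{MRR} needs a tower of subgroups with small indices and small multiplicities, and it assumes that the branching diagram is computable. Recently Bruinsma, Posta, Stokvis, Grinko and Ozols (\cite{BPSGO}) have built circuits from Mackey theory and Clifford theory, in particular for $\gl_2(\FF_q)$. Many structural problems about solvable groups have efficient quantum algorithms (\cite{Wa,IMS}), but we know of no earlier polynomial circuit for \eqref{qft} that covers even all $p$-groups.

\subsection{} Our approach has a parallel in Rosso's study \cite{Ros} of the mirabolic Hecke algebra, which is obtained by adjoining a vector to a pair of flags. The main step there is to replace the generator that translates along a line by the idempotent that averages over it. This idempotent gives rise to a commuting family, and an irreducible representation is recognized from the orbit of its joint eigenvalues.

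We apply a similar pattern repeatedly. A minimal normal subgroup of a solvable group is a vector space. If its elements commute in the algebra at hand, we average over lines, and the group acts on the joint eigenvalues through a mirabolic (that is, affine) group. If they commute only up to scalars, we adjoin a vector, after which they commute and can be averaged. In this generality the decomposition is Clifford's (\cite{Cli}), and the noncommuting case is governed by the Weil representation, as in \cite{We,Is}. What has to be shown is that every step is cheap, and that the costs of the steps add instead of multiplying.

\subsection{} We settle both questions for solvable groups. Theorem \ref{fft} states that $L(G)=O(|G|\log|G|)$, with an absolute constant. Theorem \ref{main} gives a polynomial quantum circuit for every solvable black-box group, with no condition on the derived length or on the primes dividing $|G|$.

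Sections \ref{twisted} and \ref{averaging} contain the algebra. In Section \ref{classical} we count arithmetic operations. There we also sharpen the theorem of Umans for arbitrary groups: the exponent $\omega$ is needed only for the simple groups of Lie type of bounded rank that are involved in $G$. In Section \ref{orbits} we compute canonical points in the orbits of solvable affine groups, and in Section \ref{quantum} we use them to build the quantum circuit. We end in Section \ref{beyond} by showing that the same quantum result for all finite groups would solve graph isomorphism.

\section{Twisted Group Algebras}\label{twisted}

We write $\TT$ for the complex numbers of modulus one. Logarithms are in base $2$.

\begin{defn}
A \emph{twisted group algebra} of a finite group $Q$ is a $*$-algebra $A$ with a basis $\{u_g\mid g\in Q\}$ such that
$$u_1=1,\qquad u_g^*=u_g^{-1},\qquad u_gu_h\in\TT u_{gh}.$$
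A \emph{Fourier transform} of $A$ is a $*$-isomorphism $A\to\bigoplus_\pi M_{d_\pi}(\CC)$. We let $L(A)$ be the least number of additions, subtractions and multiplications by constants that compute some Fourier transform from the coordinates in the basis $\{u_g\}$.
\end{defn}

Thus $L(G)=L(\CC[G])$. As usual, the sequence of operations and its constants may depend on $A$, and permutations of coordinates are free.

\begin{rem}\label{unitary}
Declare the $u_g$ to be orthonormal. Left multiplication is then a faithful $*$-representation, so Fourier transforms exist. Taking its trace gives
$$\|a\|^2=\sum_\pi\frac{d_\pi}{|Q|}\operatorname{Tr}\pi(a^*a).$$
Hence $\sqrt{d_\pi/|Q|}$ is the unique positive factor on the block $\pi$ that makes the transform unitary.
\end{rem}

\subsection{Removing a normal subgroup}
Let $V$ be a normal subgroup of $Q$ and let $B\subset A$ be the span of $\{u_v\mid v\in V\}$. Fix a Fourier transform $(\rho_\xi)_{\xi\in\Xi}$ of $B$, with degrees $d_\xi$ and primitive central idempotents $e_\xi$. The group $Q$ acts on $\Xi$ by $e_{g\xi}=u_ge_\xi u_g^{-1}$, and $V$ acts trivially.

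\begin{defn}
An \emph{intertwiner} for $(g,\xi)$ is a unitary matrix $W$ such that
$$\rho_{g\xi}(u_gbu_g^{-1})=W\rho_\xi(b)W^{-1}\qquad\text{for all }b\in B.$$
\end{defn}

It exists and is unique up to $\TT$. Inverses and composites of intertwiners are intertwiners, and $\rho_\xi(u_v)$ is one for $(v,\xi)$.

Choose a transversal $R\ni1$ for $Q/V$ and a base point $o$ in each orbit on $\Xi$. For $\xi\in Qo$ choose $t_\xi\in Q$ with $t_\xi o=\xi$. Let $Q_o$ be the stabilizer of $o$ and put $R_o=R\cap Q_o$. For $s\in R_o$ choose an intertwiner $W_s$ for $(s,o)$, with $W_1=1$. Let $w_s\in e_oB$ be the element with $\rho_o(w_s)=W_s$, and put
$$u'_s=w_s^*u_s\in e_oAe_o .$$
The next statement is Clifford's theorem, written in coordinates. The $E_{\eta\xi}$ are matrix units with rows and columns indexed by an orbit.

\begin{prop}\label{clifford}
The $u'_s$ are the basis of a twisted group algebra $A_o$ of $Q_o/V$, and there is a $*$-isomorphism
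$$\Phi:A\longrightarrow\bigoplus_o M_{|Qo|}(\CC)\otimes M_{d_o}(\CC)\otimes A_o$$
given as follows. For $r\in R$ and $\xi\in Qo$, put $\eta=r\xi$ and write
$$u_{t_\eta}^{-1}u_ru_{t_\xi}=c\,u_su_v,\qquad c\in\TT,\ s\in R_o,\ v\in V.$$
Let $W$ be an intertwiner for $(t_\xi,o)$. Then for $b\in e_\xi B$ we have
\begin{equation}\label{phi}
\Phi(u_rb)=E_{\eta\xi}\otimes\big(c\,W_s\rho_o(u_v)W^{-1}\big)\rho_\xi(b)W\otimes u'_s .
\end{equation}
The map $(r,\xi)\mapsto(\eta,\xi,s)$ is a bijection from $R\times Qo$ to $Qo\times Qo\times R_o$.
\end{prop}

\begin{proof}
The space $e_\eta Ae_\xi$ is the direct sum of the $u_re_\xi B$ with $r\in R$ and $r\xi=\eta$. It is zero unless $\xi$ and $\eta$ are in the same orbit. Since $u_{t_\xi}$ conjugates $e_o$ to $e_\xi$, the map
$$a\longmapsto\big(u_{t_\eta}^{-1}e_\eta ae_\xi u_{t_\xi}\big)_{\eta,\xi}$$
is a $*$-isomorphism from $A$ to $\bigoplus_oM_{|Qo|}(e_oAe_o)$.

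Each $u'_s$ is a unitary element of $e_oAe_o$ that commutes with the matrix algebra $e_oB$, and $e_oAe_o=\bigoplus_{s\in R_o}e_oBu'_s$. If $s_1s_2\in s_3V$, then $u'_{s_1}u'_{s_2}$ lies in $e_oBu'_{s_3}$ and commutes with $e_oB$, so it lies in $\TT u'_{s_3}$. Therefore $A_o$ is a twisted group algebra and $e_oAe_o=e_oB\otimes A_o$. We identify $e_oB$ with $M_{d_o}(\CC)$ by $\rho_o$, and this defines $\Phi$.

The only nonzero entry in the matrix of $u_rb$ is $c\,u_su_v(u_{t_\xi}^{-1}bu_{t_\xi})$. We have $u_se_o=u'_sw_s$ and $\rho_o(u_{t_\xi}^{-1}bu_{t_\xi})=W^{-1}\rho_\xi(b)W$, which gives \eqref{phi}. Finally, $r$ is recovered from $rV=t_\eta st_\xi^{-1}V$.
\end{proof}

\begin{cor}\label{cost}
Suppose that the chosen transform of $B$ costs at most $\kappa|V|$ operations, and that multiplying a $d\times d$ matrix on the left by any intertwiner of size $d$ costs at most $\kappa d^2$. Then
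$$\frac{L(A)}{|Q|}\leq 1+3\kappa+\max_o\frac{L(A_o)}{|Q_o/V|}.$$
\end{cor}

\begin{proof}
Writing $a=\sum_{r\in R}u_rb_r$ costs at most $|Q|$ operations. Computing all the matrices $\rho_\xi(b_r)$ costs at most $\kappa|Q|$, and they have $|Q|$ entries in total. By \eqref{phi}, we get $\Phi(a)$ by multiplying each of them on both sides by intertwiners. The transpose of $W$ is the complex conjugate of the intertwiner $W^{-1}$, so the bound for left multiplication also holds for right multiplication. It remains to transform $|Qo|^2d_o^2$ elements of $A_o$ for each $o$, and $\sum_o|Qo|^2d_o^2\,|Q_o/V|=|Q|$ by comparing dimensions.
\end{proof}

\section{Averaging idempotents and Weil operators}\label{averaging}

In this section $V$ is an abelian minimal normal subgroup of $Q$. It is then a vector space over $\Fp$ for some prime $p$, and we put $\zeta=\exp(2\pi\ii/p)$. The scalars $u_vu_{v'}u_v^{-1}u_{v'}^{-1}$ define a $Q$-invariant alternating form on $V$. Its radical is normal in $Q$, so the form is either trivial or nondegenerate.

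\subsection{The commutative case}\label{commcase}
Suppose that the form is trivial. Take a basis $v_1,\ldots,v_k$ of $V$ and rescale $u_{v_j}$ to an element $y_j$ with $y_j^p=1$. The averages over the coordinate lines,
$$e_j(a)=\frac1p\sum_{m\in\Fp}\zeta^{-am}y_j^m\qquad(a\in\Fp),$$
are commuting idempotents. We can take $\Xi=\Fp^k$, with
\begin{equation}\label{commft}
e_\xi=e_1(\xi_1)\cdots e_k(\xi_k),\qquad y^a:=\prod_jy_j^{a_j}=\sum_\xi\zeta^{a\cdot\xi}e_\xi .
\end{equation}
All intertwiners are scalars. The $p$-th power of $u_g^{-1}y_ju_g$ is $1$, so this element has the form $\zeta^{c_j}\prod_ly_l^{m_{jl}}$. It follows that
\begin{equation}\label{affine}
(g\xi)_j=\sum_lm_{jl}\xi_l+c_j .
\end{equation}
In other words, $Q$ acts on $\Xi$ through the affine group, which is the mirabolic subgroup of $\gl_{k+1}(\Fp)$.

\begin{rem}
Take $Q=\gl_k(\Fp)\ltimes\Fp^k$ and $A=\CC[Q]$, with $y_j$ the translation by the $j$-th standard vector. Let $f$ be the average over the upper triangular matrices. Then $fAf$ is the mirabolic Hecke algebra at $q=p$, and $fe_1(0)$ is the generator $e$ in the presentation of \cite[Section 4]{Ros}.
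\end{rem}

\subsection{The symplectic case}\label{sympcase}
Suppose that the form is nondegenerate, so that $|V|=p^{2k}$. Rescaling the $u_v$ for $v$ in a symplectic basis, we find generators $x_1,z_1,\ldots,x_k,z_k$ of $B$ with $x_j^p=z_j^p=1$ and $z_jx_j=\zeta x_jz_j$, all other pairs commuting. Define operators on $\CC[\Fp^k]$ by
$$\XX^a\ket{m}=\ket{m+a},\qquad\PZ^b\ket{m}=\zeta^{b\cdot m}\ket{m}.$$
Then $\Xi$ is a single point, and a Fourier transform of $B$ is
\begin{equation}\label{sympft}
\rho(x^az^b)=\XX^a\PZ^b=\sum_{m\in\Fp^k}\zeta^{b\cdot m}E_{m+a,\,m}.
\end{equation}
Every intertwiner normalizes the group $\PP=\{c\,\XX^a\PZ^b\mid c\in\TT\}$. Such matrices are usually dense, but they have short factorizations.

\begin{defn}
For odd $p$, a \emph{quadratic phase} on $\Fp^k$ is a function $\zeta^{f(m)}$, where $f$ is a polynomial of degree at most $2$. For $p=2$ it is a function $\ii^{\,m^t\Sigma m+c}$, where $\Sigma$ is a symmetric integer matrix and $c\in\ZZ$. This does not depend on the lift of $m$ to $\ZZ^k$.

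An \emph{elementary operator} on $\CC[\Fp^k]$ is an affine permutation of the basis, a multiplication by a quadratic phase, or the unitary Fourier transform in some of the coordinates.
\end{defn}

Quadratic phases are closed under products and affine substitutions, and they include $\zeta^{b\cdot m}$ and $\zeta^{m_jm_l}$. Elementary operators normalize $\PP$, and the group they generate is closed under complex conjugation. The next two lemmas are well known (see \cite{We,CCLL}); we include proofs that cover $p=2$.

\begin{lem}\label{weil}
A unitary operator $W$ that normalizes $\PP$ is, up to a scalar, a product of at most seven elementary operators. Such a product can be computed from the action of $W$ on $\PP$ in time polynomial in $k$ and $\log p$.
\end{lem}

\begin{proof}
The operator $W$ induces an element $\sigma\in\operatorname{Sp}_{2k}(\Fp)$ on $\PP/\TT$. Let $P$ be the stabilizer of the Lagrangian subspace $\{\PZ^b\}$. By the Bruhat decomposition, which is computed by Gaussian elimination, $\sigma=\sigma_1\sigma_0\sigma_2$ with $\sigma_1,\sigma_2\in P$ and with $\sigma_0$ induced by a partial Fourier transform.

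The Levi factor of $P$ is induced by linear permutations of the basis. The unipotent radical consists of the maps $\XX^a\mapsto\XX^a\PZ^{\Sigma a}$ with $\Sigma$ symmetric. These are induced by the phases $\zeta^{m^t\Sigma m/2}$ for odd $p$, and $\ii^{\,m^t\Sigma m}$ for $p=2$. So five elementary operators induce $\sigma$.

What is left of $W$ acts on $\PP$ by multiplying with a character of $\PP/\TT$. Some $\XX^a\PZ^b$ acts in the same way, and it is a product of two elementary operators. Since $\PP$ spans all operators, only a scalar remains.
\end{proof}

\begin{lem}\label{gauss}
If a product of elementary operators is a scalar $c$, then $c^{8p}=1$. The root of unity $c$ can be computed exactly in time polynomial in $k$, $\log p$ and the number of factors.
\end{lem}

\begin{proof}
Apply the factors to $\ket0$ one at a time, introducing a new variable whenever a coordinate is Fourier transformed. The result has the form $p^{-N/2}\sum_{y\in\Fp^N}\chi(y)\ket{\ell(y)}$, with $\chi$ a quadratic phase and $\ell$ affine. It equals $c\ket0$, so $c=p^{-N/2}\sum_y\chi(y)$.

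For odd $p$, diagonalizing the quadratic part turns this into a product of sums in one variable. By Gauss's formula each of them is $0$, $p$, or $\sqrt p$ times an explicit $4p$-th root of unity.

For $p=2$, the part of $\chi$ that involves $y_1$ is $\ii^{\,sy_1^2+2y_1\lambda}$, where $\lambda$ is linear in the other variables. Summing over $y_1$ gives $1+\ii^s(-1)^\lambda$. If $s$ is even, this is twice the indicator function of an affine condition, which we solve and substitute. If $s$ is odd, it equals $(1+\ii^s)\,\ii^{-s\lambda^2}$. In both cases we are left with a sum of the same kind in fewer variables, and the constant taken out is a nonnegative number times an eighth root of unity. Since $|c|=1$, the lemma follows.
\end{proof}

\section{The fast Fourier transform}\label{classical}

We use the fact that the Fourier transform on an abelian group of order $N$ costs $O(N\log N)$ operations, with constants of modulus at most $2$ (\cite{BCT}).

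\begin{thm}\label{fft}
There is an absolute constant $C$ such that $L(A)\leq C|Q|\log|Q|$ for every twisted group algebra $A$ of a solvable group $Q$. In particular $L(G)\leq C|G|\log|G|$ for every finite solvable group $G$.
\end{thm}

\begin{proof}
We argue by induction on $|Q|$, the case $Q=1$ being trivial. Let $V$ be a minimal normal subgroup, which is abelian. We claim that Corollary \ref{cost} applies with $\kappa=O(\log|V|)$.

In the commutative case, \eqref{commft} is a rescaling followed by a Fourier transform on $\Fp^k$, and the intertwiners are scalars. In the symplectic case, \eqref{sympft} is a rescaling followed by $p^k$ Fourier transforms on $\Fp^k$, one for each $a$. By Lemma \ref{weil}, an intertwiner can be applied to a column of length $d=p^k$ with $O(d\log d)$ operations. This proves the claim.

Choose $C$ such that $1+3\kappa\leq C\log|V|$ in both cases. The groups $Q_o/V$ are solvable and have order at most $|Q|/|V|$, so
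$$L(A)/|Q|\leq C\log|V|+C\log(|Q|/|V|)=C\log|Q|.\qedhere$$
\end{proof}

\begin{rem}
All constants in this algorithm have modulus at most $2$. Under that restriction, every Fourier transform on a group $G$ needs at least $\frac14|G|\log|G|$ operations (\cite{BC}). So in that model the theorem is sharp, up to the value of $C$, for each solvable group.
\end{rem}

\begin{exa}
Let $G=\operatorname{SL}_2(\FF_3)$, which is not monomial. Averaging over the center splits $\CC[G]$ into two twisted group algebras of $A_4$. In the first, the Klein subgroup is in the commutative case, with orbits of sizes $1$ and $3$, and we get the degrees $1,1,1,3$. In the second it is in the symplectic case. That algebra is $M_2(\CC)\otimes\CC[\ZZ/3\ZZ]$, which gives the degrees $2,2,2$.
\end{exa}

\subsection{Arbitrary finite groups}
This subsection is not used in the quantum algorithm. It depends on the classification of finite simple groups, and on their orders, automorphisms and Schur multipliers as given in \cite[Chapters 2, 5 and 6]{GLS}. The rank of a group of Lie type means the rank of its $BN$-pair.

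Let $\nu(G)$ be the largest order of a nonabelian composition factor of $G$. Let $\nu_r(G)$ be the largest order of a simple group of Lie type of rank at most $r$ that is a section of $G$, that is, a quotient of a subgroup. Each of these is $1$ if there is no such group.

\begin{thm}\label{general}
For every $\ee>0$ there are $C$ and $r$ such that all finite groups $G$ satisfy
$$L(G)\leq C\,\nu(G)^{\omega/2-1+\ee}\,|G|\log|G|\qquad\text{and}\qquad L(G)\leq C\,\nu_r(G)^{\omega/2-1}\,|G|^{1+\ee}.$$
\end{thm}

The proof needs a cost for each simple group that includes its automorphisms.

\begin{defn}
Let $T$ be a nonabelian simple group, with universal central extension $\tilde T$. We let $\kappa(T)$ be the least $\kappa\geq1$ for which $\tilde T$ has a Fourier transform with these two properties.
\begin{itemize}
\item[(i)] It costs at most $\kappa|T|$ operations.
\item[(ii)] Let $\pi,\pi'$ be two of its components, let $\phi\in\operatorname{Aut}\tilde T$, and let $W$ be unitary with $\pi'(\phi(g))=W\pi(g)W^{-1}$ for all $g$. Then multiplying a $d_\pi\times d_\pi$ matrix on the left by $W$ costs at most $\kappa d_\pi^2$.
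\end{itemize}
\end{defn}

\begin{lem}\label{power}
If $V\simeq T^k$, then Corollary \ref{cost} applies with $\kappa=2k\,\kappa(T)$.
\end{lem}

\begin{proof}
Write $V=T_1\times\cdots\times T_k$, and let $B_j$ be the span of the $u_v$ with $v\in T_j$. For $j\neq l$, the commutator gives a bimultiplicative map $T_j\times T_l\to\TT$, which is trivial because $T$ is perfect. So $B=B_1\otimes\cdots\otimes B_k$.

Fix isomorphisms $T\simeq T_j$. Each lifts to a unique homomorphism $\lambda_j:\tilde T\to\{cu_v\mid c\in\TT,\ v\in T_j\}$, which makes $B_j$ a quotient of $\CC[\tilde T]$. We transform $B_j$ by rescaling, extending by zero to $\tilde T$, and keeping the relevant components. This costs at most $2\kappa(T)|T|$. Treating one tensor factor at a time, we transform $B$ with at most $2k\kappa(T)|V|$ operations.

Conjugation by $u_g$ permutes the $B_j$. By uniqueness, it takes $\lambda_j$ to $\lambda_{j'}\circ\phi_j$ for some index $j'$ and some $\phi_j\in\operatorname{Aut}\tilde T$. An intertwiner of size $d$ is therefore a permutation of tensor factors composed with $W_1\otimes\cdots\otimes W_k$, where each $W_j$ is as in (ii). If $W_j$ has size $d_j$, applying it amounts to $(d/d_j)^2$ products of $d_j\times d_j$ matrices, which cost at most $\kappa(T)d^2$.
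\end{proof}

\begin{lem}\label{simple}
For every $\ee>0$ there are $C$ and $r$ such that $\kappa(T)\leq C|T|^{\omega/2-1+\ee}$ for all $T$, and $\kappa(T)\leq C|T|^\ee$ unless $T$ is of Lie type and of rank at most $r$.
\end{lem}

\begin{proof}
We have $|\tilde T|=O(|T|\log|T|)$ and $d_\pi^2\leq|T|$. By \cite{Um}, for any $\delta>0$ the map \eqref{ft} for $\tilde T$ costs $O(|\tilde T|^{\omega/2+\delta})$ operations. A change of basis in a block, or a product as in (ii), costs $O(d_\pi^{\omega+\delta})$. This proves the first bound.

For the second we use separation of variables (\cite{Cla,MR2}). Consider a chain $1=H_0\leq\cdots\leq H_m=\tilde T$ with all indices at most $I$, and put $H_j=1$ for $j<0$. Call an element \emph{local} if, for some $j$, it lies in $H_j$ and centralizes $H_{j-3}$. Suppose that
\begin{itemize}
\item[(a)] each element of $H_j$ is a product of at most $D$ local elements of $H_j$;
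\item[(b)] each automorphism of $\tilde T$ is the product of an inner one and one that preserves every $H_j$.
\end{itemize}
Choose the unitary irreducible representations of each $H_j$ so that they restrict to block sums of those chosen for $H_{j-1}$. The multiplicities in a restriction are at most the index. By Schur's lemma, the matrix of a local element then has at most $I^3$ nonzero entries in each row, so applying $\pi(g)$ costs $O(DI^3)$ per entry. A transform on $H_j$ is obtained by transforming on each coset of $H_{j-1}$, multiplying by the matrices of the coset representatives, and adding. So the transform on $\tilde T$ costs $O(mDI^4|\tilde T|)$.

If $\phi$ preserves the chain, a matrix $W$ as in (ii) for $H_j$ is a block sum of such matrices for $H_{j-1}$, followed by an $H_{j-1}$-equivariant map. The latter has at most $I$ nonzero entries in each row. By induction $W$ costs $O(mI)$ per entry. Together with (b), this gives
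$$\kappa(T)=O(mDI^4\log|T|).$$

For $T=A_n$ with $n\geq8$, let $H_j$ be the preimage of $A_{j+2}$, for $j\geq1$. The lifts of the cycles $(j,\,j+1,\,j+2)$ are local, because these cycles have odd order and the center has order $2$. Central elements are local too. So (a) holds with $D=O(n^2)$, and we can take $I=n$. Conjugation by $(1\,2)$ preserves the chain, which gives (b). Hence $\kappa(T)=n^{O(1)}$.

Let $T$ be of Lie type over $\FF_q$, of rank $n\geq9$. Then $T$ is classical and $\tilde T$ is its simply connected version. Let $J_1,\ldots,J_n$ be the subgroups generated by the pairs of opposite simple root groups. We number them along the Dynkin diagram, starting from the fork or the multiple bond if there is one, so that $J_j$ and $J_l$ commute for $|j-l|\geq3$. Put $H_j=\langle J_1,\ldots,J_{j+1}\rangle$ for $j\geq1$. The elements of each $J_l$ are local, and the order formulas give $I=q^{O(n)}$.

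By the Bruhat decomposition, an element of $H_j$ is a product of $O(n^2)$ root elements, a torus element, and a Weyl group representative. The last two are products of $O(n^2)$ elements of the $J_l$, and each root element is conjugate into some $J_l$ by a Weyl group representative. So (a) holds with $D=O(n^4)$. Diagonal and field automorphisms preserve each $J_l$. The graph automorphism exchanges $J_1$ and $J_2$ in type $D$, and in type $A$ it can be replaced by the inverse transpose, which preserves each $J_l$. This gives (b), and so $\kappa(T)=q^{O(n)}=|T|^{O(1/n)}$. The finitely many remaining alternating and sporadic groups only affect $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\kappa_0$ be the maximum of $1$ and of the $\kappa(T)$, for $T$ a nonabelian simple section of $G$. A nonabelian minimal normal subgroup has the form $T^k$ with $k\leq\log|T^k|$. By Lemma \ref{power}, the induction in the proof of Theorem \ref{fft} now gives $L(A)=O(\kappa_0|Q|\log|Q|)$ for every twisted group algebra of a section $Q$ of $G$. A simple section of $G$ is a section of a composition factor, so $|T|\leq\nu(G)$. Both bounds follow from Lemma \ref{simple}, applied with $\ee/2$.
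\end{proof}

\section{Orbits of solvable affine groups}\label{orbits}

In Section \ref{classical} the base points $o$ and the elements $t_\xi$ were built into the algorithm. A quantum circuit has to compute them, in a space of exponential size. It must also get the same base point from every point of an orbit, since otherwise the amplitudes would not interfere.

\subsection{Feasible functions}
From now on $G$ is a solvable \emph{black-box group}. This means that each element is encoded by a unique string of $n$ bits, that we have gates for multiplication and inversion, and that we are given at most $n$ generators. Solvable permutation groups and solvable matrix groups over finite fields are examples. The word `polynomial' refers to $n$. We use the following results.

\begin{itemize}
\item[(F1)] (\cite{Wa,IMS}) In quantum polynomial time, with arbitrarily small constant error, we can find $g_1,\ldots,g_l$ such that the groups $G_i=\langle g_i,\ldots,g_l\rangle$ form a composition series of $G$, together with the primes $p_i=[G_i:G_{i+1}]$. Given $g\in G$, we can find the \emph{exponents} $0\leq a_i<p_i$ with $g=g_1^{a_1}\cdots g_l^{a_l}$.
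\item[(F2)] (\cite{IMS}) Given a function on a solvable black-box group whose fibers are the cosets of a normal subgroup, we can find generators of that subgroup in quantum polynomial time.
\item[(F3)] (\cite{Sh,Ki}) Integers can be factored, and discrete logarithms in finite fields can be found, in quantum polynomial time.
\item[(F4)] (\cite{Ron}) Over a finite field, Las Vegas polynomial time algorithms find a composition series of a module given by matrices, and the primitive central idempotents of a semisimple algebra.
\end{itemize}

We fix the series in (F1) once and for all. For $H\leq G$, let $I(H)$ be the set of $i$ with $H\cap G_i\neq H\cap G_{i+1}$. Each coset $gH$ has exactly one element whose exponents vanish on $I(H)$, and we call it \emph{reduced}. For $i\in I(H)$, the set $H\cap g_iG_{i+1}$ is a coset of $H\cap G_{i+1}$. The reduced elements of these cosets are the \emph{canonical generators} of $H$, and subgroups are always stored in this form.

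Given access to exponents, noncommutative Gaussian elimination (\cite[Section 8.3]{HEO}) computes canonical generators and reduced elements in polynomial time. It also writes any element of $H$ as an ordered product of powers of the canonical generators. Applied to $H$ in place of $G$, it numbers the cosets of a subgroup $K\leq H$ from $0$ to $[H:K]-1$, and recovers a coset from its number.

We need classical randomness only in (F4) and in finding a generator of the multiplicative group of a finite field, which can be checked using (F3). By repetition, the failure probability can be made so small that one random string works for all inputs of a given polynomial length, except with probability $2^{-n}$. This is Adleman's argument (\cite{Ad}). We fix such a string too.

\begin{defn}
A function is \emph{feasible} if it is computed by a deterministic polynomial time algorithm that reads the fixed series and the fixed string, and that may ask for the following: group operations, exponents, factorizations, discrete logarithms, and the canonical generators of the kernel of a homomorphism $H\to\gl_k(\Fp)$ given on the canonical generators of $H$.
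\end{defn}

Each request has a unique correct answer, which (F1)--(F3) find with bounded error. By majority voting and uncomputation (\cite{BBBV}), a feasible function can be evaluated in superposition, with error $\ee$, by a circuit of size polynomial in $n$ and $\log(1/\ee)$. In particular, we can multiply basis vectors by feasible roots of unity, and we can apply in place a bijection that is feasible in both directions.

\begin{lem}\label{minimal}
Given $N\trianglelefteq H\leq G$ with $N\neq H$, it is feasible to find a minimal normal subgroup of $H/N$, a basis of it, and the coordinates of its elements.
\end{lem}

\begin{proof}
Chains of subgroups have length at most $n$, so normal closures, and hence the derived series of $H/N$, are feasible. Start with the last nontrivial term of this series. Take a prime $p$ dividing its order, pass to the subgroup of $p$-th powers if that is nontrivial, and repeat. We end with an elementary abelian normal subgroup $K/N$. The canonical generators of $K$ indexed by $I(K)\setminus I(N)$ give a basis, and elimination gives coordinates. Now apply (F4) to find an irreducible $H$-submodule.
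\end{proof}

\subsection{Canonical points}
\begin{thm}\label{canon}
Let $H\leq G$ act affinely on $X=\Fp^k$, with $k$ and $\log p$ polynomially bounded. There is a feasible function that takes $H$, the action and a point $\xi\in X$, and returns $o\in X$, an element $t\in H$ with $to=\xi$, and the stabilizer $H_o$. For fixed $H$ and a fixed action, $o$ depends only on the orbit $H\xi$.
\end{thm}

The recursion below follows the canonical labeling method of Babai and Luks (\cite{BL}) and Luks's treatment of solvable matrix groups (\cite{Lu}), whose running time depends polynomially on the largest prime dividing the order. We use the theorem of P\'alfy and Wolf (\cite{Pa,Wo}): an irreducible solvable linear group on a finite vector space $Y$ has order at most $|Y|^{9/4}$, and a primitive solvable permutation group of degree $m$ has order at most $m^{13/4}$.

\begin{lem}\label{descent}
Let $Y$ be a vector space over $\Fp$, let $F\subset\End(Y)$ be a field, and suppose that $H$ acts on $Y$ irreducibly by $F$-linear maps, with $r=\dim_FY>1$. It is feasible to find a subgroup $K\leq H$ and a field $F\subset F'\subset\End(Y)$ commuting with $K$ such that, for some $2\leq m\leq r$,
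\begin{itemize}
\item[(i)] $[H:K]\leq m^7$;
\item[(ii)] every composition factor of the $F'K$-module $Y$ has dimension at most $r/m$ over $F'$.
\end{itemize}
Here irreducible means that $Y$ is a simple $FH$-module.
\end{lem}

\begin{proof}
Let $\bar H$ be the image of $H$ in $\gl_F(Y)$ and put $Z=\bar H\cap F^\times$. Since $r>1$, we have $Z\neq\bar H$. The preimage of $Z$ is the kernel of the action of $H$ on $\End_F(Y)$, so Lemma \ref{minimal} gives a minimal normal subgroup $E/Z$ of $\bar H/Z$. Let $D\neq F$ be the $F$-span of $E$. It is an algebra on which $H$ acts by conjugation. If $J$ is its radical, then $JY$ is a proper submodule of $Y$, so $J=0$. There are three cases.

Case 1: $D$ is a field. Take $F'=D$ and $m=[D:F]$, and let $K$ be the kernel of the action on $D$. Then $H/K$ embeds in the Galois group, which has order $m$, and $\dim_{F'}Y=r/m$.

Case 2: $D$ is commutative but not a field. Since $Y$ is irreducible, $H$ permutes the primitive idempotents of $D$ transitively. There are at most $r$ of them, so we can find a partition into $m\geq2$ blocks that $H$ permutes primitively. Let $K$ be the kernel of the action on the blocks, and take $F'=F$. Then $[H:K]\leq m^{13/4}$. The sums of the idempotents in the blocks cut $Y$ into $m$ submodules for $K$, each of dimension $r/m$.

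Case 3: $D$ is not commutative. By minimality, the commutator pairing $E/Z\times E/Z\to F^\times$ is nondegenerate. Representatives of $E/Z$ are then eigenvectors for conjugation by $E$, with distinct characters, so they are a basis of $D$. Every nonzero ideal contains one of them, and only the representative of $Z$ is central. Thus $D$ is central simple over $F$, and by Wedderburn's theorem $D\simeq M_m(F)$ with $m^2=|E/Z|$.

Take $F'=F$ and let $K$ be the kernel of the action on $D$. The diagonal matrix units cut $Y$ into $m$ submodules for $K$, each of dimension $r/m$, which proves (ii). The group induced by $H$ on $E/Z$ is irreducible, so it has order at most $m^{9/2}$. An element that acts trivially on $E/Z$ acts on $D$ through a member of $\Hom(E/Z,F^\times)$. Hence $[H:K]\leq m^{9/2}m^2\leq m^7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canon}]
Let $Y$ be the space of translations of $X$. We add to the input a field $F\subset\End(Y)$ that commutes with $H$, starting from $F=\Fp$, and we recurse on $r=\dim_FY$. Series, bases, origins and coset representatives are always computed from the group, the action and the field, without looking at $\xi$. We need three procedures.

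\emph{Dimension one.} Identify $X$ with $F$, so that $hx=a(h)x+b(h)$. Let $H_1=\ker a$ and let $H_2$ be the kernel of the action. Using discrete logarithms, find $c\in H$ such that $\alpha=a(c)$ generates $a(H)$, taking $c=1$ if $a(H)=1$. Move the origin to a fixed point of $c$. Then $H=H_1\langle c\rangle$, and $U=b(H_1)$ is a vector space over $F_0=\Fp(\alpha)$. Choose an $F_0$-complement $U'$ of $U$ in $F$, a basis of $U'$, and a generator $\gamma$ of $F_0^\times$.

Write $\xi=u+\xi'$ with $u\in U$ and $\xi'\in U'$. Its orbit is $U+\langle\alpha\rangle\xi'$. If $\xi'=0$, take $o=0$; then $H_o=\langle H_2,c\rangle$. Otherwise, let $o$ be the unique element of $\langle\alpha\rangle\xi'$ whose first nonzero coordinate is $\gamma^j$ with $0\leq j<[F_0^\times:\langle\alpha\rangle]$; then $H_o=H_2$. In both cases we take $t=h_1c^i$, where $\alpha^io=\xi'$ and $h_1\in H_1$ satisfies $b(h_1)=u$. These are found by discrete logarithms and linear algebra.

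\emph{Passing along a series.} Let $0=Y_0\subset\cdots\subset Y_s=Y$ be $FH$-submodules. Solve the problem for the image of $\xi$ in $X/Y_{s-1}$, and call the answer $(o_1,t_1,H_{o_1})$. The fiber over $o_1$ is an affine space over $Y_{s-1}$, and it meets $H\xi$ exactly in the $H_{o_1}$-orbit of $t_1^{-1}\xi$. The fiber, the group $H_{o_1}$ and this smaller orbit depend only on $H\xi$. We continue with them, and at the end we multiply the elements $t_1,t_2,\ldots$. This makes one recursive call for each factor $Y_j/Y_{j-1}$.

\emph{Passing to a subgroup.} Let $H=\bigsqcup_jh_jK$. Solve the problem for $K$ and each point $h_j^{-1}\xi$, with answers $(o_j,t_j,K_{o_j})$. The $o_j$ are the base points of all the $K$-orbits in $H\xi$. So the lexicographically least of them, which we call $o$, depends only on $H\xi$. We have
$$\{h\in H\mid ho=\xi\}=\bigcup_{j:\ o_j=o}h_jt_jK_o .$$
Let $t$ be the first $h_jt_j$ that occurs here. Then $H_o$ is generated by $K_o$ and the elements $t^{-1}h_jt_j$ with $o_j=o$.

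The algorithm is as follows. If $r=1$, use the first procedure. If $Y$ is reducible, pass along a composition series. Otherwise pass to the subgroup $K$ and the field $F'$ of Lemma \ref{descent}, and solve each resulting problem by passing along an $F'K$-composition series.

Every recursive call has a smaller value of $r$. We claim that the recursion tree has at most $r^8$ leaves. Let $r_1,r_2,\ldots$ be the dimensions of the factors of the series used, so that $\sum r_j\leq r$. By induction, the number of leaves is at most $\sum r_j^8\leq r^8$ in the reducible case, and at most
$$m^7\sum_jr_j^8\leq m^7(r/m)^7\sum_jr_j\leq r^8$$
in the irreducible case. The depth is at most $r$. Each node takes polynomial time, because the indices are at most $r^7$ and subgroups have at most $n$ canonical generators.
\end{proof}

\section{The quantum Fourier transform}\label{quantum}

\subsection{Adjoining a vector}
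One difficulty remains. Computing a structure constant of $A_o$ from its definition takes several structure constants of $A$. Since we may need $\log|G|$ steps, this recursion could take exponential time. We avoid it by realizing every intermediate algebra directly, as the image of a single averaging idempotent.

Let $\mu$ be the group of all roots of unity. Consider a space
$$\EE=\CC[\FF_{p_1}^{k_1}]\otimes\cdots\otimes\CC[\FF_{p_m}^{k_m}],$$
where now $p_1,\ldots,p_m$ is any list of primes dividing $|G|$. Let $\WW$ be the group of operators $c\,W_1\otimes\cdots\otimes W_m$, where $c\in\mu$ and each $W_j$ is a product of elementary operators. We regard $G\times\WW$ as a group of unitary elements of $\CC[G]\otimes\End(\EE)$.

Elements of $\WW$ have a normal form: we take for $W_j$ the product that Lemma \ref{weil} computes from its action on $\PP$, and we store $c$ as a rational number modulo $1$. By Lemma \ref{gauss}, products, inverses and complex conjugates can be put in normal form in polynomial time.

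\begin{defn}
A \emph{model} consists of a space $\EE$ as above and subgroups $S\trianglelefteq\tilde H\leq G\times\WW$ such that
$$\tilde H\cap\WW=\mu,\qquad S\cap\mu=1,\qquad(\dim\EE)^2\leq|S|.$$
We write $N\trianglelefteq H$ for the projections of $S$ and $\tilde H$ to $G$, so that $S\simeq N$, and we put $Q=H/N$. The \emph{algebra of the model} is the span of $\tilde He_S$, where
$$e_S=\frac1{|S|}\sum_{x\in S}x .$$
\end{defn}

We store a model by listing the elements of $\tilde H$ with $c=1$ that lie over the canonical generators of $H$, and the elements of $S$ that lie over the canonical generators of $N$.

For $g\in Q$, write the reduced element of the coset $g$ in terms of the canonical generators of $H$, and substitute their stored lifts. This gives an element $\tilde g\in\tilde H$. The elements $u_g=\tilde ge_S$ are nonzero, and they are supported on distinct cosets of $N$. They make the algebra of the model into a twisted group algebra of $Q$, with structure constants in $\mu$. For example, $\CC[G]$ comes from the model with $\EE=\CC$, $\tilde H=G\times\mu$ and $S=1$.

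\begin{lem}\label{constants}
All models have descriptions of length bounded by one polynomial in $n$. The structure constants are a feasible function of the model and of two elements of $Q$.
\end{lem}

\begin{proof}
We have $\dim\EE\leq|G|$, so only the scalars $c$ of the elements of $S$ need to be bounded. Such an element has order dividing $|G|$. Hence each $W_j^{|G|}$ is a scalar, of order dividing $8p_j$ by Lemma \ref{gauss}, and so $c^{8|G|^2}=1$.

For $g,h\in Q$, the element $(\widetilde{gh})^{-1}\tilde g\tilde h$ lies over an element of $N$. Writing the latter in the canonical generators of $N$, we find the element of $S$ above it. The ratio of the two is the scalar by which $u_gu_h$ differs from $u_{gh}$. With repeated squaring, all this takes polynomially many operations in $G\times\WW$.
\end{proof}

Let $A$ be the algebra of a model with $Q\neq1$. Lemma \ref{minimal} gives a minimal normal subgroup $V=K/N$. For $R$ we take the classes of the elements of $H$ that are reduced modulo $K$; these elements are also reduced modulo $N$. By Lemma \ref{constants}, the commutator form on $V$ is feasible. So are the generators $y_j$ or $x_j,z_j$ of Section \ref{averaging}, which we obtain by rescaling with roots of unity, and so is the action of $Q$ on them.

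\begin{prop}\label{newmodel}
Let $o\in\Xi$ and let $H_o$ be its stabilizer in $H$. For a suitable choice of the intertwiners $W_s$, the algebra $A_o$, with its basis $\{u'_s\}$, is isomorphic to the algebra of a model with groups $K\trianglelefteq H_o$. The new model, and the $W_s$ in normal form, are feasible functions of the old model, $o$, $H_o$ and $s$.
\end{prop}

\begin{proof}
Let $\EE_o$ be the space of $\rho_o$. It is $\CC$ in the commutative case and $\CC[\Fp^k]$ in the symplectic case. Let $\tilde K\leq\tilde H_o$ be the preimages of $K\leq H_o$ in $\tilde H$. Put $\EE'=\EE\otimes\EE_o$ and
\begin{align*}
S'&=\{x\otimes\overline{\rho_o(xe_S)}\mid x\in\tilde K\},\\
\tilde H'&=\{h\otimes\overline W\mid h\in\tilde H_o,\ W\text{ an intertwiner for }(h,o)\}.
\end{align*}
Here the bar is complex conjugation, and $W$ is required to be a root of unity times a product of elementary operators. Such a $W$ exists by Lemma \ref{weil}, and it is unique up to $\mu$ by Lemma \ref{gauss}. So $\tilde H'$ is a group that projects onto $H_o$ with kernel $\mu$.

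The map $x\mapsto x\otimes\overline{\rho_o(xe_S)}$ is a homomorphism with kernel $\mu$, so $S'$ projects isomorphically onto $K$. It is contained in $\tilde H'$, and it is normal by the definition of an intertwiner. Since $(\dim\EE_o)^2\leq|V|$, we have obtained a model.

Now send $h\otimes\overline W$ to $w^*h\in e_oAe_o$, where $w\in e_oB$ is defined by $\rho_o(w)=W$. This is well defined, because replacing $(h,W)$ by $(ch,cW)$ changes neither side. The element $w^*h$ commutes with $e_oB$, so
$$(w_1^*h_1)(w_2^*h_2)=w_2^*w_1^*h_1h_2=(w_1w_2)^*h_1h_2 .$$
Thus our map is a homomorphism. It sends $S'$ to $e_o$, and it sends $c\in\mu$ to $ce_o$.

For $s\in R_o$, the lifts of $s$ in the old and the new model lie over the same element of $G$. The new lift is therefore $\tilde s\otimes\overline{W_s}$ for a unique intertwiner $W_s$. With this choice it is sent to $u'_s$, so the two bases have the same structure constants. Finally, every element we need is computed by Lemmas \ref{weil}, \ref{gauss} and \ref{constants}.
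\end{proof}

\subsection{The circuit}
\begin{thm}\label{main}
There is a quantum polynomial time algorithm which, given a solvable black-box group $G$, outputs with probability at least $2/3$ a classical string with the following properties.
\begin{itemize}
\item[(i)] The string determines a Fourier transform on $G$, and distinct binary names of polynomial length for its components $\pi$.
\item[(ii)] From the string and any $\ee>0$ one can construct, in time polynomial in $n$ and $\log(1/\ee)$, a quantum circuit that performs \eqref{qft} and returns its work qubits to zero, with error at most $\ee$ in operator norm on $\CC[G]$.
\end{itemize}
\end{thm}

\begin{proof}
The string consists of the composition series and the random bits fixed in Section \ref{orbits}. Starting with $\CC[G]$, we apply Proposition \ref{clifford} repeatedly, and we keep a model of each algebra by Proposition \ref{newmodel}. In the commutative case, $o$, $t_\xi$ and $H_o$ are given by Theorem \ref{canon} for the action \eqref{affine}. In the symplectic case there is only one point, and we take $t_o=1$. The order of $Q$ is at least halved each time, so after at most $n$ rounds all the algebras are equal to $\CC$. The composite of the maps $\Phi$ is then a Fourier transform, and we name each component by its list of base points. This proves (i).

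The circuit follows the same rounds. Before a round, its registers hold a list of base points, the row and column indices produced so far, and an element $g$ of the current group $Q$, stored as a reduced element. The current model is a feasible function of the list: it is obtained by at most $n$ applications of Theorem \ref{canon} and Proposition \ref{newmodel}, and by Lemma \ref{constants} the inputs do not grow. We compute it at the start of the round, use it as a control, and uncompute it at the end. If $Q=1$, the round does nothing. Otherwise there are two cases.

Case 1: $V$ is in the commutative case. Write $u_g=c_gu_ry^a$ with $r\in R$, and apply $\ket g\mapsto c_g\ket{r,a}$. Next apply the quantum Fourier transform of $\Fp^k$ to $a$, which by \eqref{commft} expresses the state in terms of the $u_re_\xi$. Finally apply
$$\ket{r,\xi}\longmapsto c\,W_s\rho_o(u_v)\,\ket{o}\ket{\eta,\xi}\ket{s},$$
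in the notation of \eqref{phi}. The coefficient is a feasible root of unity. On the right, $\eta$ and $\xi$ are stored as the numbers of the cosets $t_\eta H_o$ and $t_\xi H_o$. The bijection is feasible in both directions, by Theorem \ref{canon} and the formula $rV=t_\eta st_\xi^{-1}V$. The round performs $p^{-k/2}\Phi$.

Case 2: $V$ is in the symplectic case. Write $u_g=c_gu_sx^az^b$ with $s\in R$, and apply $\ket g\mapsto c_g\ket{a,b}\ket s$. Apply the Fourier transform to $b$ and add the result to $a$. This gives
$$c_g\,p^{-k/2}\sum_m\zeta^{b\cdot m}\ket{m+a,m}\ket s,$$
which encodes the matrix \eqref{sympft}. By \eqref{phi}, it remains to apply $W_s$ to the row register. We compute its normal form from $s$, apply the scalar and the seven elementary operators, and uncompute. Each elementary operator is an affine bijection, a feasible phase, or a product of Fourier transforms on $\Fp$. Again the round performs $p^{-k/2}\Phi$.

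After the last round, we combine the row indices into one number $i$, and the column indices into one number $j$. The ranges of the separate indices are feasible functions of the name $\pi$, so this is a feasible bijection. The whole map is an isometry, and on each block it is a positive multiple of the Fourier transform in (i). By Remark \ref{unitary}, it is \eqref{qft}.

We have used polynomially many feasible operations and Fourier transforms on cyclic groups of prime order dividing $|G|$. Each can be performed with error $\delta$ at a cost polynomial in $n$ and $\log(1/\delta)$; for the cyclic transforms see \cite{Ki}. Errors in operator norm add, so we may take $\delta$ to be $\ee$ divided by a polynomial in $n$.
\end{proof}

\begin{exa}
The theorem applies to the group of upper triangular matrices in $\gl_m(\FF_q)$ and to all its subgroups, with circuits of size polynomial in $m$, $\log q$ and $\log(1/\ee)$. No classification of the irreducible representations of the unitriangular groups is known, and none is needed, because the circuit produces its own names for them.
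\end{exa}

\section{Beyond solvable groups}\label{beyond}

The quantum algorithm has to tell orbits apart. This is true of any circuit for \eqref{qft}, whatever bases and names it uses.

\begin{prop}
If the conclusion of Theorem \ref{main} holds for the groups $G=\FF_2^{\binom m2}\rtimes S_m$, then graph isomorphism can be decided in quantum polynomial time.
\end{prop}

\begin{proof}
A graph $\Gamma$ on $m$ vertices defines a character of the normal subgroup $V=\FF_2^{\binom m2}$. Let $e_\Gamma$ be its idempotent and let $f$ be the average over $S_m$. The elements $e_\Gamma f$ are a basis of $\CC[G]f$. The group $V$ acts on them by distinct characters, and $S_m$ permutes them as it permutes graphs. Hence each isomorphism class of graphs spans an irreducible left ideal, and different classes give nonisomorphic representations.

The state $|G|^{-1/2}\sum_{v,\sigma}(-1)^{\Gamma\cdot v}\ket{v\sigma}$ is proportional to $e_\Gamma f$ and can be prepared in polynomial time. If we apply \eqref{qft} and measure the name $\pi$, we obtain a complete isomorphism invariant of $\Gamma$.
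\end{proof}

\begin{rem}
There is no such obstacle for $L(G)$. By the proof of Theorem \ref{general}, the bound $L(G)=|G|^{1+o(1)}$ for all finite groups would follow if $\kappa(T)=|T|^{o(1)}$ in each family of simple groups of Lie type of fixed rank. We have not proved this estimate, so the conjecture for arbitrary finite groups is not settled here.
\end{rem}

\begin{thebibliography}{BPSGO}
\bibitem[Ad]{Ad} L. Adleman: \emph{Two theorems on random polynomial time}, Proc. 19th FOCS (1978), 75--83.
\bibitem[BL]{BL} L. Babai, E. M. Luks: \emph{Canonical labeling of graphs}, Proc. 15th STOC (1983), 171--183.
\bibitem[Ba]{Ba} U. Baum: \emph{Existence and efficient construction of fast Fourier transforms on supersolvable groups}, Comput. Complexity \textbf{1} (1991), 235--256.
\bibitem[BC]{BC} U. Baum, M. Clausen: \emph{Some lower and upper complexity bounds for generalized Fourier transforms and their inverses}, SIAM J. Comput. \textbf{20} (1991), 451--459.
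\bibitem[BCT]{BCT} U. Baum, M. Clausen, B. Tietz: \emph{Improved upper complexity bounds for the discrete Fourier transform}, Appl. Algebra Engrg. Comm. Comput. \textbf{2} (1991), 35--43.
\bibitem[Bea]{Bea} R. Beals: \emph{Quantum computation of Fourier transforms over symmetric groups}, Proc. 29th STOC (1997), 48--53.
\bibitem[BBBV]{BBBV} C. H. Bennett, E. Bernstein, G. Brassard, U. Vazirani: \emph{Strengths and weaknesses of quantum computing}, SIAM J. Comput. \textbf{26} (1997), 1510--1523.
\bibitem[Bet]{Bet} T. Beth: \emph{On the computational complexity of the general discrete Fourier transform}, Theoret. Comput. Sci. \textbf{51} (1987), 331--339.
\bibitem[BPSGO]{BPSGO} C. Bruinsma, P. M. Posta, J. Stokvis, D. Grinko, M. Ozols: \emph{Quantum Fourier transform toolbox}, arXiv:2608.28573.
\bibitem[CCLL]{CCLL} J.-Y. Cai, X. Chen, R. Lipton, P. Lu: \emph{On tractable exponential sums}, Frontiers in Algorithmics, Springer (2010), 148--159.
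\bibitem[CvD]{CvD} A. M. Childs, W. van Dam: \emph{Quantum algorithms for algebraic problems}, Rev. Mod. Phys. \textbf{82} (2010), 1--52.
\bibitem[Cla]{Cla} M. Clausen: \emph{Fast generalized Fourier transforms}, Theoret. Comput. Sci. \textbf{67} (1989), 55--63.
\bibitem[Cli]{Cli} A. H. Clifford: \emph{Representations induced in an invariant subgroup}, Ann. of Math. \textbf{38} (1937), 533--550.
\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons, R. Solomon: \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem[HEO]{HEO} D. F. Holt, B. Eick, E. A. O'Brien: \emph{Handbook of computational group theory}, Chapman \& Hall/CRC, 2005.
\bibitem[Ho]{Ho} P. H{\o}yer: \emph{Efficient quantum transforms}, arXiv:quant-ph/9702028.
\bibitem[HU]{HU} C. C.-Y. Hsu, C. Umans: \emph{A new algorithm for fast generalized DFTs}, ACM Trans. Algorithms \textbf{16} (2020), no. 1.
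\bibitem[Is]{Is} I. M. Isaacs: \emph{Characters of solvable and symplectic groups}, Amer. J. Math. \textbf{95} (1973), 594--635.
\bibitem[IMS]{IMS} G. Ivanyos, F. Magniez, M. Santha: \emph{Efficient quantum algorithms for some instances of the non-abelian hidden subgroup problem}, Internat. J. Found. Comput. Sci. \textbf{14} (2003), 723--739.
\bibitem[Ki]{Ki} A. Yu. Kitaev: \emph{Quantum measurements and the abelian stabilizer problem}, arXiv:quant-ph/9511026.
\bibitem[Lu]{Lu} E. M. Luks: \emph{Computing in solvable matrix groups}, Proc. 33rd FOCS (1992), 111--120.
\bibitem[MR1]{MR1} D. K. Maslen, D. N. Rockmore: \emph{Generalized FFTs: a survey of some recent results}, Groups and Computation II, Amer. Math. Soc. (1997), 183--237.
\bibitem[MR2]{MR2} D. K. Maslen, D. N. Rockmore: \emph{Separation of variables and the computation of Fourier transforms on finite groups, I}, J. Amer. Math. Soc. \textbf{10} (1997), 169--214.
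\bibitem[MRR]{MRR} C. Moore, D. Rockmore, A. Russell: \emph{Generic quantum Fourier transforms}, ACM Trans. Algorithms \textbf{2} (2006), 707--723.
\bibitem[Pa]{Pa} P. P. P\'alfy: \emph{A polynomial bound for the orders of primitive solvable groups}, J. Algebra \textbf{77} (1982), 127--137.
\bibitem[PRB]{PRB} M. P\"uschel, M. R\"otteler, T. Beth: \emph{Fast quantum Fourier transforms for a class of non-abelian groups}, arXiv:quant-ph/9807064.
\bibitem[Roc]{Roc} D. Rockmore: \emph{Fast Fourier analysis for abelian group extensions}, Adv. in Appl. Math. \textbf{11} (1990), 164--204.
\bibitem[Ron]{Ron} L. R\'onyai: \emph{Computing the structure of finite algebras}, J. Symbolic Comput. \textbf{9} (1990), 355--373.
\bibitem[Ros]{Ros} D. Rosso: \emph{The mirabolic Hecke algebra}, J. Algebra \textbf{405} (2014), 179--212.
\bibitem[Sh]{Sh} P. W. Shor: \emph{Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer}, SIAM J. Comput. \textbf{26} (1997), 1484--1509.
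\bibitem[Um]{Um} C. Umans: \emph{Fast generalized DFTs for all finite groups}, Proc. 60th FOCS (2019), 793--805.
\bibitem[Wa]{Wa} J. Watrous: \emph{Quantum algorithms for solvable groups}, Proc. 33rd STOC (2001), 60--67.
\bibitem[We]{We} A. Weil: \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.
\bibitem[Wo]{Wo} T. R. Wolf: \emph{Solvable and nilpotent subgroups of $GL(n,q^m)$}, Canad. J. Math. \textbf{34} (1982), 1097--1111.
\end{thebibliography}
\end{document}
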